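\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pdet}{{\det}^{+}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Calibrated Determinant Weights:\\ Nearly Ramanujan 2-Lifts of All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every graph of maximum degree $d$ has a signing whose adjacency matrix has norm at most
$2\sqrt{d-1}+O(d^{-1/2-1/200})$, which is less than $2\sqrt d$ when $d$ is large.
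The conjecture of Bilu and Linial that no error term is needed was recently disproved, and the best previous upper bound was $\sqrt{5(d-1)}$.

We also treat irregular graphs.
If the maximum degree or the girth of a graph is large, then it has a signing whose norm is at most $1+\epsilon$ times the spectral radius of its universal cover.
None of our bounds depends on the number of vertices.

The proof weights signings by a high power of a product of two determinants, whose diagonals are chosen by solving a maximization problem.
\end{abstract}

\section{Introduction}

Bilu and Linial~\cite{BL} showed how to build expanders from signed adjacency matrices of small norm, and they conjectured that every $d$-regular graph has a signing of norm at most $2\sqrt{d-1}$.
Marcus, Spielman and Srivastava~\cite{MSS} proved that the largest eigenvalue can always be kept within this bound.
Their theorem settles the conjecture for bipartite graphs, but it gives no control of the smallest eigenvalue of other graphs.
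The conjecture is now known to be false in every degree~\cite{Xu,Bei1}, and the best general upper bound~\cite{Bei2} exceeds the conjectured one by a factor of $\sqrt5/2$.
In this paper we show that the conjecture fails only by an additive term that is $o(d^{-1/2})$.

To control both ends of the spectrum, we place one barrier above the signed matrix and another below it, and we weight each signing by the determinants of the two gaps.
The difficulty with such weights is that one end of the spectrum might be tight when the other is loose.
We overcome it by giving each vertex its own two barrier heights, and choosing the heights to maximize a normalized partition function.
At the maximum, the first derivatives fix the mean of every diagonal entry of both resolvents, and the second derivatives bound their fluctuations.
We call the resulting distribution on signings a ``calibrated measure''.
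It remains to show that the maximizing heights are low, and we do this by resampling the signs at a single vertex.

\section{Technical Introduction and Preliminaries}

\subsection{Signings and 2-Lifts}

Let $G=(V,E)$ be a finite simple graph with adjacency matrix $A$.
For a \emph{signing} $s:E\to\{\pm1\}$, the matrix $A_s$ is obtained from $A$ by multiplying the two entries of each edge by its sign.
A signing encodes a 2-lift of $G$, whose spectrum consists of the eigenvalues of $A$ and the \emph{new} eigenvalues, those of $A_s$~\cite[Lemma~3.1]{BL}.

Our main result, Theorem~\ref{thm:main}, is that every graph of maximum degree at most $d$ has a signing with
\begin{equation}\label{eq:main}
\|A_s\|\le 2\sqrt{d-1}+C\,d^{-1/2-1/200},
\end{equation}
where $C$ is an absolute constant.
So every $d$-regular graph is the base of an infinite tower of 2-lifts in which all new eigenvalues obey this bound in absolute value.
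The main term cannot be lowered, because every signing of a $d$-regular graph of large girth has norm at least $2\sqrt{d-1}-o(1)$.
The error term cannot be removed, because of the counterexamples in~\cite{Xu,Bei1}.

\subsection{Irregular Graphs and Universal Covers}

Let $T$ be the universal covering tree of a connected graph $G$, and let $\rho(T)$ be the norm of its adjacency operator.
The general form of the theorem of~\cite{MSS} provides a signing whose largest eigenvalue is at most $\rho(T)$.
We prove a two-sided version, Theorem~\ref{thm:irregular}: there is a signing with
\[
\|A_s\|\le(1+\epsilon)\rho(T)
\]
as soon as either the maximum degree or the girth of $G$ exceeds a threshold that depends only on $\epsilon$.
The statement about girth applies in every degree, including degree $3$.

\subsection{Related Work}

Bilu and Linial proved the two-sided bound $O(\sqrt{d\log^3d})$.
The work of Ravichandran and Srivastava~\cite{RS} gives $2\sqrt{2(d-1)}$; see also~\cite{XZ,Huang}.
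The coefficient of $\sqrt{d-1}$ was reduced to $(3+\sqrt5)/2$ by Lin and Zhou~\cite{LZ}, and then to $1+\sqrt2$ and to $\sqrt5$ by Beiruty~\cite{Bei1,Bei2}.
Xu~\cite{Xu} found the first counterexample to the conjecture, for $d=3$.
Beiruty~\cite{Bei1} found counterexamples for all $d\ge3$, and remarks that for large $d$ they can be made to exceed $2\sqrt{d-1}$ by $cd^{-15/2}$.

Uniformly random signings achieve the coefficient $2+o(1)$ under hypotheses that involve the number $n$ of vertices: when $d\gg\log n$~\cite{BvH}, or when balls of radius $\gg(\log\log n)^2$ contain at most one cycle and $d$ is small~\cite{MOP}.
Hall, Puder and Sawin~\cite{HPS} extended the one-sided theorem to lifts of every order.
Huang, McKenzie and Yau~\cite{HMY} proved that there are infinitely many non-bipartite Ramanujan graphs of every degree, but their result does not concern lifts of a prescribed graph.

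The weight $\det(rI-A_s)\det(rI+A_s)$, and its analysis by inserting and deleting vertices, come from Jadbabaie, Saberi and Sra~\cite{JSS} and were developed in~\cite{Bei1,Bei2}.
Section~\ref{sec:girth} combines that analysis with Godsil's path trees~\cite{God}.
Akbas and Sra~\cite{AS} use determinant-weighted partition functions in matrix discrepancy.
Our optimization of the diagonal is in the spirit of Gurvits's capacity~\cite{Gur} and of Lehner's formula for free norms~\cite{Leh}.
Section~\ref{sec:shift} follows the usual pattern of proofs of the local semicircle law~\cite{EY}.

\subsection{Notation and Standard Facts}

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, $|\cdot|$ for Euclidean length, and $t^+=\max(t,0)$.
For a symmetric matrix $H$, we set $\pdet H=\det H$ if $H\succ0$, and $\pdet H=0$ otherwise.

Let $H\succ0$ and $R=H^{-1}$.
We denote by $R^v$ the matrix obtained by deleting row and column $v$ of $H$, inverting, and padding with zeros.
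If $h$ is column $v$ of $H$ with its diagonal entry set to zero, then the Schur complement formulas read
\begin{equation}\label{eq:schur}
\frac1{R(v,v)}=H(v,v)-h^TR^vh,\quad
Re_v=R(v,v)(e_v-R^vh),\quad
R-R^v=\frac{Re_ve_v^TR}{R(v,v)}.
\end{equation}
In particular, $0\preceq R^v\preceq R$, and $R-R^v$ has rank one.

We use $\E_\sigma$ for an average over independent uniform signs, and $\|\cdot\|_k$ for the $L^k$ norm under a product measure.
For every matrix $B$ we have $\|\sigma^TB\sigma-\tr B\|_2^2\le2\|B\|_F^2$.
We will need two classical inequalities.

\begin{theorem}[Bonami; see Theorem 9.21 in \cite{OD}]\label{thm:bonami}
If $f$ is a polynomial of degree at most $2$ in independent uniform signs, then $\|f\|_k\le(k-1)\|f\|_2$ for all $k\ge2$.
\end{theorem}

\begin{theorem}[Brascamp and Lieb, Theorem 5.1 in \cite{BrL}]\label{thm:brl}
If a probability density is the product of a log-concave function and $e^{-x^TBx/2}$, where $B\succ0$, then its covariance matrix is at most $B^{-1}$.
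\end{theorem}

\section{Determinant Weights and Path Trees}\label{sec:girth}

We begin with graphs of large girth, for which fixed barriers suffice.
The reason is that a tree-like neighborhood bounds both resolvents from below, and then an upper bound on their product is also an upper bound on their sum.

\begin{theorem}\label{thm:girth}
Let $L\ge1$ be an integer, and let $\lambda=1+O(L^{-1}\log 2L)$ be the solution of $(\lambda-1)\lambda^{2L+1}=1$ with $\lambda>1$.
Every connected graph of girth at least $2L+2$ has a signing with $\|A_s\|\le\lambda\rho(T)$.
\end{theorem}

\begin{proof}
Fix $x>\rho(T)$ and let $r=\lambda x$.
As there are finitely many signings, it suffices to find one of norm less than $r$.

For $v\in S\subseteq V$, consider the path tree of $G[S]$ at $v$.
Its vertices are the paths in $G[S]$ that start at $v$, and each path is joined to its one-step extensions.
It is a subtree of $T$.
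Let $\Gamma(S,v)$ be the root entry of its resolvent at $x$.
Let $\gamma_j(S,v)$ be the root entry of the resolvent at $r$ of its part of depth at most $j$.
Put $U=S\setminus\{v\}$, and let $u$ range over the neighbors of $v$ in $U$.
By \eqref{eq:schur},
\begin{equation}\label{eq:tree}
\frac1{\Gamma(S,v)}=x-\sum_u\Gamma(U,u),\qquad
\frac1{\gamma_{j+1}(S,v)}=r-\sum_u\gamma_j(U,u).
\end{equation}
The quantity $r-1/\gamma_j(S,v)$ is the sum of $r^{1-|W|}$ over the closed walks $W$ of depth at most $j$ that visit the root only at their two ends.
Likewise, $x-1/\Gamma(S,v)$ is the sum of $x^{1-|W|}$ over such walks of every depth.
A walk that reaches depth $L+1$ has length at least $2L+2$, so
\begin{equation}\label{eq:tail}
\frac1{\gamma_L(S,v)}-\frac1{\gamma_{L+1}(S,v)}\le\lambda^{-2L-1}x=r-x.
\end{equation}

Let $Z(S)$ be the average of $\pdet(rI-A_s)\,\pdet(rI+A_s)$ over the signings of $G[S]$, with $Z(\emptyset)=1$.
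We prove by induction on $|S|$ that
\begin{equation}\label{eq:induct}
Z(S)\ge\frac{Z(U)}{\gamma_L(S,v)\,\Gamma(S,v)}\qquad\text{for all }v\in S.
\end{equation}
This gives $Z(V)>0$, and hence the theorem.

By induction, $Z(U)>0$.
Draw a signing of $G[U]$ with probability proportional to its term in $Z(U)$, and let $R_\pm=(rI\mp A_s)^{-1}$.
Draw independent uniform signs for the edges from $v$ to $U$, let $\sigma\in\R^U$ be the resulting column, and set $y_\pm=r-\sigma^TR_\pm\sigma$.
Then
\[
Z(S)/Z(U)=\E\left[\max(y_+,0)\max(y_-,0)\right].
\]
Every ball of radius $L$ in $G[S]$ or $G[U]$ induces a tree, namely the truncated path tree, and signs on a tree can be removed by a diagonal conjugation.
Since deleting vertices only decreases a resolvent, we obtain
\[
R_\pm(u,u)\ge\gamma_L(U,u),\qquad
y_\pm\le r-\sum_u\gamma_{L-1}(U,u)=\frac1{\gamma_L(S,v)}=:y_0.
\]
Cramer's rule and the inductive hypothesis give
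\[
\E[R_+(u,u)R_-(u,u)]\le Z(U\setminus\{u\})/Z(U)\le\gamma_L(U,u)\Gamma(U,u).
\]
Expanding $(R_+(u,u)-\gamma_L(U,u))(R_-(u,u)-\gamma_L(U,u))\ge0$, we conclude that
$\E[R_+(u,u)+R_-(u,u)]\le\Gamma(U,u)+\gamma_L(U,u)$.
So, by \eqref{eq:tree} and \eqref{eq:tail},
\[
\E[y_++y_-]\ge(r-x)+\frac1{\Gamma(S,v)}+\frac1{\gamma_{L+1}(S,v)}\ge\frac1{\Gamma(S,v)}+y_0.
\]
Finally, $\max(y_+,0)\max(y_-,0)\ge y_0(y_++y_--y_0)$ whenever $y_\pm\le y_0$.
This proves \eqref{eq:induct}.
\end{proof}

\section{Calibrated Measures}\label{sec:calibrated}

In the presence of short cycles we no longer have these lower bounds on the resolvents.
We will instead force the resolvents to have the right means.

Fix $\Lambda\ge1$.
From now on, $C$, $c$ and implied constants are positive and depend only on $\Lambda$, and $d$ is sufficiently large in terms of $\Lambda$.
We set
\[
p=\lfloor d^{1/200}\rfloor .
\]
A quantity is \emph{negligible} if it is $O(e^{-cp})$.
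It remains so after multiplication by a fixed power of $d$.

Let $G$ have maximum degree at most $d$, and let its edges carry positive weights with $w_{uv}^2\le\Lambda/d$.
Put $W_v=\sum_{u\sim v}w_{uv}^2$.
For a signing $s$, let $X$ be the symmetric matrix with entries $s(uv)w_{uv}$ on the edges and zeros elsewhere.
For $a_+,a_-\in\R^V$, define
\[
H_\pm=\diag(a_\pm)\mp X,\qquad
Z(a_+,a_-)=\sum_s\left(\pdet H_+\,\pdet H_-\right)^p.
\]

\begin{definition}
Choose $(a_+,a_-)$ to maximize
\begin{equation}\label{eq:objective}
Z(a_+,a_-)\exp\Big(-p\sum_v\big(a_+(v)+a_-(v)\big)\Big).
\end{equation}
The \emph{calibrated measure} gives each signing a probability proportional to its term in $Z(a_+,a_-)$.
We write $\E$, $\Pr$ and $\Var$ with respect to this measure, and set $R_\pm=H_\pm^{-1}$.
\end{definition}

The maximum exists and is positive.
Indeed, \eqref{eq:objective} is continuous, is positive when all coordinates are large, and tends to zero at infinity by Hadamard's inequality.
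Every signing of positive probability satisfies $\pm X\prec\diag(a_\pm)$, so our goal is to bound $a_\pm$ from above.
Negating $s$ exchanges the roles of the two barriers.
Thus, everything that we prove about $+$ also holds for $-$.

\begin{lemma}\label{lem:calibration}
For every vertex $v$ and every diagonal matrix $D$,
\begin{enumerate}
\item[(a)] $\E R_\pm(v,v)=1$;
\item[(b)] $\Var(\tr DR_\pm)\le p^{-1}\,\E\tr(DR_\pm DR_\pm)$;
\item[(c)] $\E(1+R_\pm(v,v))^p\le e^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add $tD$ to $H_+$.
Signings of weight zero contribute $O(|t|^p)$ to $Z$, so the first two derivatives of the logarithm of \eqref{eq:objective} at $t=0$ are
\[
p\,\E\tr DR_+-p\tr D
\qquad\text{and}\qquad
p^2\Var(\tr DR_+)-p\,\E\tr(DR_+DR_+).
\]
The first is zero and the second is nonpositive, which gives (a) and (b).
Raising $a_+(v)$ by $1$ multiplies each positive weight by $(1+R_+(v,v))^p$, and by maximality it multiplies $Z$ by at most $e^p$.
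This gives (c).
\end{proof}

By (c), the diagonal entries of $R_\pm$ have bounded moments of every fixed order, and $\Pr[R_\pm(v,v)>2]\le(e/3)^p$ is negligible.

Now fix a vertex $v$ with neighborhood $N$, and abbreviate $\alpha_\pm=a_\pm(v)$ and $g=R_+(v,v)$.
Split a signing into the vector $\sigma\in\{\pm1\}^N$ of signs at $v$ and the remaining signs $\omega$.
Let $\pi(\omega)$ be the weight of $\omega$ in the graph without $v$, defined with the same $a_\pm$ and $p$.
When $\pi(\omega)>0$, define the positive semidefinite matrices
\[
M_\pm(i,j)=w_{vi}w_{vj}R_\pm^v(i,j),\qquad i,j\in N,
\]
which depend only on $\omega$, and the functions
\[
q_\pm=\sigma^TM_\pm\sigma,\qquad
\xi_\pm=q_\pm-\tr M_\pm,\qquad
y_\pm=(\alpha_\pm-q_\pm)^+,\qquad
\phi=y_+y_-.
\]
The weight of $(\omega,\sigma)$ is $\pi(\omega)\phi^p$, and $g=1/y_+$ almost surely.
Let $\cE$ be the set of $\omega$ for which $\pi(\omega)>0$ and all diagonal entries of $M_\pm$ are at most $2\Lambda/d$.
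As $R_\pm^v\preceq R_\pm$, its complement has negligible probability.

\begin{lemma}\label{lem:density}
We have $1\le\alpha_\pm\le C$.
Moreover, there is a probability measure $\nu$ on $\cE$ such that
$\E[f\one_\cE]\le C^p\,\E_\nu\E_\sigma[f\phi^p]$ for every $f\ge0$.
\end{lemma}

\begin{proof}
Since $g\ge1/\alpha_+$ and $\E g=1$, we have $\alpha_+\ge1$, and similarly $\alpha_-\ge1$.
Let $\nu$ be proportional to $\pi$ on $\cE$, and let $Z_0=2^{|N|}\sum_{\omega\in\cE}\pi(\omega)$.
Then $\E[f\one_\cE]=(Z_0/Z)\,\E_\nu\E_\sigma[f\phi^p]$.

For $\omega\in\cE$, at least half of the vectors $\sigma$ have $q_++q_-\le8\Lambda$, by Markov's inequality.
So, raising both $\alpha_+$ and $\alpha_-$ by $8\Lambda$ produces a partition function of at least $Z_0(\alpha_+\alpha_-)^p/2$.
By maximality,
\[
Z_0/Z\le2e^{16\Lambda p}(\alpha_+\alpha_-)^{-p}\le C^p.
\]
As $\E g=1$ and $\E g^2\le C$, the event $\{g\ge1/2\}\cap\cE$ has probability at least $c$.
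On this event $\phi\le2\alpha_-$.
Hence $c\le2e^{16\Lambda p}(2/\alpha_+)^p$, which bounds $\alpha_+$.
\end{proof}

\begin{corollary}\label{cor:density}
\begin{enumerate}
\item[(a)] For some constant $c_0>0$, the complement of the event $\cG=\{\omega\in\cE:\E_\sigma\phi^p\ge c_0^p\}$ has negligible probability.
\item[(b)] If a matrix $B$ depends only on $\omega$ and $\|B\|_F\le K$ almost surely, then $\E|\sigma^TB\sigma-\tr B|\le CpK$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), Lemma~\ref{lem:density} gives $\Pr[\cE\setminus\cG]\le(Cc_0)^p$.
For (b), set $B=0$ for every $\omega$ of probability zero, and let $f=|\sigma^TB\sigma-\tr B|$.
Since $\phi\le C$, Lemma~\ref{lem:density} and Theorem~\ref{thm:bonami} give
\[
\E[f\one_\cE]\le(\E[f^p\one_\cE])^{1/p}\le C(\E_\nu\E_\sigma f^p)^{1/p}\le CpK.
\]
Outside $\cE$ we use $f\le2dK$.
\end{proof}

The next lemma reduces the problem of bounding $\alpha_+$ to one about the signs at $v$ alone.
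For $\omega\in\cG$, define
\[
F=y_+^{p-2}y_-^p,\qquad
\bar\xi=\frac{\E_\sigma[\xi_+F]}{\E_\sigma F}.
\]

\begin{lemma}\label{lem:master}
There is a constant $C_1$ such that, with $Y=\bar\xi+C_1\|M_+\|_F^2/p$,
\[
(\alpha_+-1-W_v)\,\E g^2+\frac{(\alpha_+-1)^2}{d}\le\E[\one_\cG\,g^2Y]+O(e^{-cp}).
\]
\end{lemma}

\begin{proof}
We drop the subscript $+$.
By \eqref{eq:schur}, the matrix $\widetilde M=(w_{vi}w_{vj}R(i,j))_{i,j\in N}$ equals $M+gM\sigma\sigma^TM$.
Let $\tau=\tr\widetilde M$, so that $\E\tau=W_v$.
Since $|M\sigma|^2\le\|M\|q$ and $1+gq=\alpha g$, we have $\|\widetilde M\|_F\le\alpha g\|M\|_F$.
Lemma~\ref{lem:calibration}(b), with $D(i,i)=w_{vi}^2$ on $N$ and zero elsewhere, therefore gives
\begin{equation}\label{eq:var}
\Var\tau\le\frac{\alpha^2}p\,\E\left[g^2\|M\|_F^2\right].
\end{equation}
The variables $g$ and $\tau$ have bounded moments, $|\xi|\le\alpha+\tau$, and $\|M\|_F\le\tau$.
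By Cauchy--Schwarz, events of negligible probability thus contribute negligibly to the expectations below.

Multiply the identity $\alpha=1/g+\tau-g|M\sigma|^2+\xi$ by $g^2$ and take expectations.
As $\E g=1$, we find
\[
(\alpha-1-W_v)\,\E g^2+\E\left[g^3|M\sigma|^2\right]
=-\Var g+\E[(g^2-1)(\tau-W_v)]+\E[g^2\xi].
\]
When $g\le2$, we have $|(g^2-1)(\tau-W_v)|\le(g-1)^2+3(\tau-W_v)^2$.
So the first two terms on the right sum to at most $3\Var\tau$ plus a negligible amount, and we apply \eqref{eq:var}.
Given $\omega$, the law of $\sigma$ is proportional to $\phi^p$, and $g^2\phi^p=F$.
Hence $\E[\one_\cG g^2\xi]=\E[\one_\cG g^2\bar\xi]$.

On the left, $|M\sigma|^2\ge q^2/d$, and Cauchy--Schwarz gives
\[
\E[g^3q^2]=\E[g(\alpha g-1)^2]\,\E g\ge(\alpha\,\E g^2-1)^2\ge(\alpha-1)^2.\qedhere
\]
\end{proof}

\section{The main result}\label{sec:main}

Our first bound on $\bar\xi$ says that the weight $F$ pushes $q_+$ below its mean, up to a small error, no matter how $M_-$ is related to $M_+$.
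It is proved in Section~\ref{sec:forms}.

\begin{theorem}\label{thm:star1}
For every $\omega\in\cG$, we have $\bar\xi\le-c\|M_+\|_F^2+Cp^4/d$.
\end{theorem}

The negative term absorbs the variance term in Lemma~\ref{lem:master}, so that
\begin{equation}\label{eq:Ycrude}
Y\le Cp^4/d\quad\text{on }\cG .
\end{equation}
Dividing the inequality of that lemma by $\E g^2\ge1$ proves the following.

\begin{theorem}\label{thm:weighted}
For every vertex $v$, we have $a_\pm(v)\le1+W_v+Cp^4/d$.
\end{theorem}

With all weights equal to $d^{-1/2}$, this already gives $\|A_s\|\le2\sqrt d+o(1)$.
Other weights give the irregular case.

\begin{theorem}\label{thm:irregular}
For every $\epsilon>0$ there is an $n_0$ such that every connected graph whose maximum degree or girth is at least $n_0$ has a signing with $\|A_s\|\le(1+\epsilon)\rho(T)$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:girth} covers large girth.
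Suppose that the maximum degree $d$ is large and that $\epsilon<1$.
Write $\rho=\rho(T)$, and note that $\rho\ge\sqrt d$ because $T$ contains a star with $d$ edges.
Let $r=(1+\epsilon)\rho$ and $J=(rI-A_T)^{-1}$, so that $\|J\|\le1/(\epsilon\rho)$.
Let $b_v$ be the diagonal entry of $J$ at any lift $\tilde v$ of $v$; it does not depend on the lift.
Then $1/r\le b_v\le1/(\epsilon\rho)$.

The formulas \eqref{eq:schur} hold for $J$.
They give $1/b_v=r-\sum_{\tilde u\sim\tilde v}J^{\tilde v}(\tilde u,\tilde u)$ and $\tr(J-J^{\tilde v})\le\|J\|$.
Therefore
\[
\frac1{b_v}+\sum_{u\sim v}b_u\le r+\frac1{\epsilon\rho}.
\]
Apply Theorem~\ref{thm:weighted} with $w_{uv}=\sqrt{b_ub_v}$ and $\Lambda=\epsilon^{-2}$.
As $X=\diag(b)^{1/2}A_s\diag(b)^{1/2}$, every signing of positive probability satisfies
\[
\|A_s\|\le\max_{v,\pm}\frac{a_\pm(v)}{b_v}\le r+\frac1{\epsilon\rho}+\frac{Cp^4r}{d}\le(1+2\epsilon)\rho
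\]
when $d$ is large.
Replacing $\epsilon$ by $\epsilon/2$ finishes the proof.
\end{proof}

To pass from $2\sqrt d$ to $2\sqrt{d-1}$, we must evaluate the terms of order $1/d$ in Lemma~\ref{lem:master}.
Write $\langle M,M'\rangle=\sum_{i\ne j}M(i,j)M'(i,j)$ for the off-diagonal inner product.
The following refinement is also proved in Section~\ref{sec:forms}.

\begin{theorem}\label{thm:star2}
Let $\omega\in\cG$, and suppose that $\|M_\pm\|_F\le p^{-8}$ and $|\alpha_\pm-\tr M_\pm-1|\le p^{-8}$.
Then, with $\Delta=\tr M_+^2+\tr M_+M_-+1/d$,
\[
\bar\xi\le-2(p-2)\langle M_+,M_+\rangle-2p\langle M_+,M_-\rangle+C\Delta/p .
\]
\end{theorem}

The term $\langle M_+,M_-\rangle$ can be negative when $v$ lies in many triangles.
The next two lemmas show that the hypotheses of Theorem~\ref{thm:star2} usually hold, and that on average the first term compensates for the second.
In both, $G$ is $d$-regular, all weights equal $d^{-1/2}$, and $\Lambda=1$.
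We put $\delta=pd^{-1/8}\le p^{-24}$.
The proofs are in Section~\ref{sec:shift}.

\begin{lemma}\label{lem:typical}
For every vertex $v$, each of the quantities
\[
|\alpha_\pm-2|,\qquad \E|R_\pm(v,v)-1|,\qquad \E\|M_\pm\|_F,\qquad \E\sum_{i\in N}|M_\pm(i,i)-1/d|
\]
is at most $C\delta$.
\end{lemma}

\begin{lemma}\label{lem:pair}
There are random matrices $0\preceq\hM_\pm\preceq M_\pm$ with $\|\hM_\pm\|_F^2\le4p^8/d$ such that, for all $k_+,k_-\in[0,p]$,
\[
d\,\E\left[k_+\tr\hM_+^2+k_-\tr\hM_+\hM_-\right]\ge\tfrac12\left(\sqrt{k_+}+\sqrt{k_-}\right)^2-C/p .
\]
\end{lemma}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $d\ge3$, every graph of maximum degree at most $d$ has a signing with
\[
\|A_s\|\le2\sqrt{d-1}+Cd^{-1/2-1/200}.
\]
In particular, $\|A_s\|<2\sqrt d$ when $d$ is sufficiently large.
\end{theorem}

\begin{proof}
As $\|A_s\|\le d$, we may assume that $d$ is large.
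We may also assume that $G$ is $d$-regular.
Indeed, if we repeatedly take two copies of the graph and join the twin vertices of degree less than $d$, we reach a $d$-regular graph that contains $G$ as an induced subgraph.

Give every edge weight $d^{-1/2}$, and fix $v$.
Let $\cT\subseteq\cG$ be the event on which, for both choices of sign,
\[
\|M_\pm\|_F\le p^{-8}\quad\text{and}\quad\sum_{i\in N}|M_\pm(i,i)-1/d|\le p^{-8}/2 .
\]
Lemma~\ref{lem:typical} and Markov's inequality give $\Pr[\cT^c]\le Cp^{-16}$.
Since $g\le2$ outside a negligible event, we also have $\E|g^2-1|\le C\delta$.
Consequently,
\begin{equation}\label{eq:rare}
\E[g^2\one_{\cT^c}]+\E|g^2\one_\cT-1|\le Cp^{-16}.
\end{equation}

On $\cT$ the hypotheses of Theorem~\ref{thm:star2} hold, and $\sum_iM_+(i,i)M_\pm(i,i)=(1+O(p^{-8}))/d$.
So there are constants $C_2$ and $C_3$ such that, with $k_+=p-2-C_2/p$ and $k_-=p-C_2/p$,
\[
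Y\le\frac2d\Big(k_++k_-+\frac{C_3}p\Big)-2k_+\tr M_+^2-2k_-\tr M_+M_-\quad\text{on }\cT .
\]
The trace of a product of two positive semidefinite matrices is monotone in each factor.
We may therefore replace $M_\pm$ by $\hM_\pm$ on the right.
Call the resulting random variable $\widehat Y$.
By Lemma~\ref{lem:pair}, $|\widehat Y|\le Cp^9/d$ and
\[
\E\widehat Y\le\frac1d\Big(\big(\sqrt{k_-}-\sqrt{k_+}\big)^2+\frac Cp\Big)\le\frac C{pd},
\]
where the last step uses $k_--k_+=2$.
Combining this with \eqref{eq:Ycrude} and \eqref{eq:rare} yields
\[
\E[\one_\cG g^2Y]\le\E[\one_\cT g^2\widehat Y]+\frac{Cp^4}d\,\E[g^2\one_{\cT^c}]\le\frac C{pd}.
\]
Lemma~\ref{lem:master} now says that $(\alpha_+-2)\,\E g^2+(\alpha_+-1)^2/d\le C/(pd)$.
Both $\E g^2$ and $(\alpha_+-1)^2$ are $1+O(\delta)$, so
\[
\alpha_+\le2-\frac1d+\frac C{pd}.
\]
This holds at every vertex and for both barriers.
Hence every signing of positive probability has
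\[
\|A_s\|\le2\sqrt d-\frac1{\sqrt d}+\frac C{p\sqrt d}=2\sqrt{d-1}+O\Big(\frac1{p\sqrt d}\Big).\qedhere
\]
\end{proof}

\section{Quadratic forms in random signs}\label{sec:forms}

In this section $\omega\in\cG$ is fixed and $\sigma$ is uniform.
We prove Theorem~\ref{thm:star1} by replacing the signs with Gaussians, following Lindeberg, and then using log-concavity.

\begin{proof}[Proof of Theorem~\ref{thm:star1}]
Regard $q_\pm$, $\xi_\pm$, $y_\pm$, $\phi$ and $F$ as functions of $x\in\R^N$.
Wherever $y_\pm>0$,
\[
|\partial_iq_\pm|\le2\sqrt{M_\pm(i,i)\,q_\pm}\le C/\sqrt d,\qquad |\partial_i^2q_\pm|\le C/d,
\]
and $y_\pm$ and $\xi_\pm$ are bounded.
It follows that $\phi$ is $C/\sqrt d$-Lipschitz in each coordinate.
It also follows that each $f\in\{\phi^p,F,\xi_+F\}$ is four times continuously differentiable, with
\[
|\partial_i^4f|\le Cp^4d^{-2}\phi^{p-6}.
\]

Let $\gamma$ be a standard Gaussian vector.
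Let $x^{(j)}$ agree with $\gamma$ in the first $j$ coordinates and with $\sigma$ in the rest, and put $n_j=\|\phi(x^{(j)})\|_p$.
Thus $n_0\ge c_0$.
Suppose that $n_{j-1}\ge c_0/2$, and expand $f$ to third order about zero in coordinate $j$.
The variables $\sigma_j$ and $\gamma_j$ have the same first three moments, so only the remainders matter.
At any point between $0$ and $t$ in this coordinate, $\phi$ is at most $\phi(x^{(j-1)})+C(1+|t|)/\sqrt d$.
By Minkowski's inequality, the expectation of the $(p-6)$th power of this bound is at most
\[
\big(n_{j-1}+C(1+|t|)/\sqrt d\big)^{p-6}\le Cn_{j-1}^p\,e^{Cp(1+|t|)/\sqrt d}.
\]
We multiply by $t^4$, average over $t=\gamma_j$ or $t=\sigma_j$, and use $p\le\sqrt d$, to obtain
\[
|\E f(x^{(j)})-\E f(x^{(j-1)})|\le Cp^4d^{-2}n_{j-1}^p .
\]
Taking $f=\phi^p$ shows inductively that $n_0^p/2\le n_j^p\le2n_0^p$ for all $j$, which justifies the supposition.
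Since $\phi^p\le CF$, summing over $j$ gives
\begin{equation}\label{eq:lindeberg}
|\E_\gamma f-\E_\sigma f|\le Cp^4d^{-1}\,\E_\sigma F .
\end{equation}

The function $t\mapsto-(p-2)\log(\alpha_+-t)-t/2$ is convex and increasing on $[0,\alpha_+)$, and $q_+$ is convex.
So $y_+^{p-2}e^{q_+/2}$ is log-concave, as is $y_-^p$.
The density proportional to $Fe^{-|x|^2/2}$ is even, and by Theorem~\ref{thm:brl} its covariance is at most $(I+M_+)^{-1}$.
As $\|M_+\|\le\tr M_+\le C$,
\[
\frac{\E_\gamma[\xi_+F]}{\E_\gamma F}\le\tr\big(M_+(I+M_+)^{-1}\big)-\tr M_+\le-c\|M_+\|_F^2 .
\]
The theorem follows by applying \eqref{eq:lindeberg} to $F$ and to $\xi_+F$.
\end{proof}

Under the hypotheses of Theorem~\ref{thm:star2}, the weight $F$ is nearly constant and can be expanded directly.
Some care is needed because $\|M_-\|_F^2$ is not controlled by $\Delta$.

\begin{proof}[Proof of Theorem~\ref{thm:star2}]
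Let $\epsilon=p^{-8}$ and $\theta_\pm=1/(\alpha_\pm-\tr M_\pm)=1+O(\epsilon)$.
Then $F$ is proportional to $f_+(\xi_+)f_-(\xi_-)$, where
\[
f_+(t)=\big((1-\theta_+t)^+\big)^{p-2},\qquad f_-(t)=\big((1-\theta_-t)^+\big)^p .
\]
We have $|f_\pm^{(k)}(t)|\le Cp^ke^{2p|t|}$ for $0\le k\le3$.
By Theorem~\ref{thm:bonami}, if $\zeta$ has degree at most $2$ and $\|\zeta\|_2=O(\epsilon)$, then $e^{p|\zeta|}$ has bounded moments of every fixed order.
In the Taylor expansions below, H\"older's inequality and Theorem~\ref{thm:bonami} therefore let us replace each exponential factor by a constant, and each polynomial factor by its $L^2$ norm.
Since $\E_\sigma\xi_+^2=2\langle M_+,M_+\rangle$, this gives
\begin{align}
\E_\sigma[f_+(\xi_+)f_-(\xi_-)]&=1+O(p\epsilon),\label{eq:norm}\\
\E_\sigma[\xi_+(f_+(\xi_+)-1)f_-(\xi_-)]&=-2(p-2)\langle M_+,M_+\rangle+O(p^2\epsilon\Delta).\label{eq:first}
\end{align}

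It remains to estimate $\E_\sigma[\xi_+f_-(\xi_-)]=\sum_{i\ne j}M_+(i,j)\,\E_\sigma[\sigma_i\sigma_jf_-(\xi_-)]$.
Let $h=M_-\sigma$.
The entries of $M_-$ are $O(1/d)$, and row $i$ has squared length at most $\|M_-\|M_-(i,i)=O(\epsilon/d)$.
For $i\ne j$, write
\[
\xi_-=\zeta+2\sigma_i\ell_i+2\sigma_j\ell_j+2\sigma_i\sigma_jM_-(i,j),
\]
where $\zeta$ and the linear forms $\ell_i,\ell_j$ do not involve $\sigma_i$ or $\sigma_j$.
The variables $\ell_i,\ell_j,h_i,h_j$ and $\xi_--\zeta$ have $L^2$ norm $O(\sqrt{\epsilon/d})$, while $h_i-\ell_i$ and $h_j-\ell_j$ are $O(1/d)$.
Expanding $f_-$ to second order about $\zeta$, and then undoing the substitutions, we get
\begin{align*}
\E_\sigma[\sigma_i\sigma_jf_-(\xi_-)]
&=2M_-(i,j)\,\E_\sigma f_-'(\zeta)+4\,\E_\sigma[\ell_i\ell_jf_-''(\zeta)]+O(p^3(\epsilon/d)^{3/2})\\
&=2M_-(i,j)\,\E_\sigma f_-'(\xi_-)+4\,\E_\sigma[h_ih_jf_-''(\xi_-)]+O(p^3\epsilon^{1/2}d^{-3/2}).
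\end{align*}
We multiply by $M_+(i,j)$, sum over $i\ne j$, and treat the three terms in turn.

As $\E_\sigma f_-'(\xi_-)=-p+O(p^2\epsilon)$ and $|\langle M_+,M_-\rangle|\le C\Delta$, the first contributes $-2p\langle M_+,M_-\rangle+O(p^2\epsilon\Delta)$.
As $f_-''\ge0$ and $M_+(i,i)\ge0$, the second contributes at most
\[
4\,\E_\sigma[h^TM_+h\,f_-''(\xi_-)]\le Cp^2\|h^TM_+h\|_2\le Cp^2\tr(M_-M_+M_-)\le Cp^2\epsilon\tr M_+M_- .
\]
As $\sum_{i,j}|M_+(i,j)|\le d\|M_+\|_F\le d^{3/2}\Delta$, the third contributes $O(p^3\epsilon^{1/2}\Delta)=O(\Delta/p)$.

Adding \eqref{eq:first} shows that $\E_\sigma[\xi_+f_+(\xi_+)f_-(\xi_-)]$ obeys the claimed bound.
That bound is $O(p\Delta)$ in absolute value, so dividing by \eqref{eq:norm} changes it by only $O(p^2\epsilon\Delta)$.
\end{proof}

\section{Shifted resolvents}\label{sec:shift}

We now prove Lemmas~\ref{lem:typical} and~\ref{lem:pair}.
Here $G$ is $d$-regular and $X=A_s/\sqrt d$.
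The resolvents $R_\pm$ may have large norm, so we compare them with resolvents taken a little farther from the spectrum.
For $d^{-1/4}\le\eta\le1$, set
\[
z=2+\eta,\qquad Q_\pm=(zI\mp X)^{-1},
\]
and let $\hM_\pm$ be the $N\times N$ submatrix of $Q_\pm^v/d$.
Theorem~\ref{thm:weighted} gives $a_\pm\le2+\eta/2$.
So, almost surely,
\[
0\prec Q_\pm\preceq R_\pm,\qquad \|Q_\pm\|\le2/\eta,\qquad 0\preceq\hM_\pm\preceq M_\pm,\qquad \|\hM_\pm\|_F\le\frac2{\eta\sqrt d}.
\]
Let $m\in(0,1)$ solve $m+1/m=z$.
Then $c\sqrt\eta\le1-m\le C\sqrt\eta$.

We omit the subscript $\pm$ when either choice is allowed.
Let $\bar Q(v)$ and $\bar R(v)$ be the averages of $Q(u,u)$ and $R(u,u)$ over the neighbors $u$ of $v$.
Since $Q-Q^v$ has rank one,
\begin{equation}\label{eq:rankone}
0\le\bar Q(v)-\tr\hM\le2/(\eta d).
\end{equation}
By Corollary~\ref{cor:density}(b), the error $\beta_v=\sigma^T\hM\sigma-\bar Q(v)$ therefore has $\E|\beta_v|\le Cp/(\eta\sqrt d)$.
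The first formula of \eqref{eq:schur} says that $1/Q(v,v)=z-\bar Q(v)-\beta_v$, or equivalently that
\begin{equation}\label{eq:dyson}
Q(v,v)-m=m\,Q(v,v)\left(\bar Q(v)-m+\beta_v\right).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Take $\eta=d^{-1/4}$, and let $\ell=\max_v\E(m-Q(v,v))^+$.
On the event $Q(v,v)<m$, the factor $mQ(v,v)$ in \eqref{eq:dyson} is at most $m^2$.
Hence $\ell\le m^2\ell+Cp/(\eta\sqrt d)$, and so $\ell\le Cp\eta^{-3/2}d^{-1/2}=C\delta$.
As $1-m\le C\delta$, we have $\E(1-Q(v,v))^+\le C\delta$ for every $v$.
Since $R(v,v)\ge Q(v,v)$ and $\E R(v,v)=1$, it follows that
\[
\E[R(v,v)-Q(v,v)]\le C\delta,\qquad \E|R(v,v)-1|=2\,\E(1-R(v,v))^+\le C\delta .
\]
Together with \eqref{eq:rankone}, this gives $\E[\bar R(v)-\tr\hM]\le C\delta$.
The bounds on $M$ now follow from
\begin{align*}
\|M\|_F&\le\|\hM\|_F+\tr(M-\hM)\le2d^{-1/4}+\bar R(v)-\tr\hM,\\
\sum_{i\in N}|M(i,i)-R(i,i)/d|&=\bar R(v)-\tr M\le\bar R(v)-\tr\hM .
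\end{align*}
Finally, $R(v,v)\ge Q(v,v)\ge1/z$, so
\[
\alpha=\frac1{R(v,v)}+\sigma^TM\sigma\ge\frac1{R(v,v)}+z-\frac1{Q(v,v)}\ge2-z^2\big(R(v,v)-Q(v,v)\big).
\]
Taking expectations gives $\alpha\ge2-C\delta$.
The upper bound on $\alpha$ is Theorem~\ref{thm:weighted}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Take $\eta=p^{-4}$, which gives the stated bound on $\|\hM_\pm\|_F$.
Let $\ell=\max_{u,\pm}\E|Q_\pm(u,u)-m|$.
In \eqref{eq:dyson} we use $Q(u,u)\le1+|R(u,u)-1|$ and $|\bar Q(u)-m|\le2/\eta$ for the main term, and $Q(u,u)\le2/\eta$ for the term with $\beta_u$.
By Lemma~\ref{lem:typical},
\[
\ell\le m\ell+C\delta\eta^{-1}+Cp\eta^{-2}d^{-1/2},\qquad\text{and so}\qquad\ell\le C\delta\eta^{-3/2}.
\]

Let $\chi$ be the indicator vector of $N$, let $\Pi=\diag(\chi)$, and let $P=A/d$.
Define a vector $K_\pm\in\R^V$ by $K_\pm(u)=\E(Q_+\Pi Q_\pm)(u,u)$.
If $\sigma_u$ denotes column $u$ of $A_s$, then the second formula of \eqref{eq:schur} gives
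\[
(Q_+\Pi Q_\pm)(u,u)=Q_+(u,u)\,Q_\pm(u,u)\left(\chi(u)\pm d^{-1}\sigma_u^TQ_+^u\Pi Q_\pm^u\sigma_u\right).
\]
The last factor is $O(\eta^{-2})$, so replacing the first two factors by $m^2$ changes the expectation by $O(\ell\eta^{-3})$.
The matrix $Q_+^u\Pi Q_\pm^u$ does not depend on $\sigma_u$, and its submatrix on the neighbors of $u$ has Frobenius norm $O(\eta^{-2}\sqrt d)$.
By Corollary~\ref{cor:density}(b) at $u$, we may replace the quadratic form by the trace of that submatrix, at a cost of $O(p\eta^{-2}d^{-1/2})$.
We may then remove the superscripts $u$ at a cost of $O(\eta^{-2}/d)$, as this changes the matrix by one of rank at most $2$ and norm $O(\eta^{-2})$.
We have shown that, in every coordinate,
\[
K_\pm=m^2(\chi\pm PK_\pm)+O(\delta\eta^{-9/2}).
\]
Since $P$ is stochastic and $1-m^2\ge c\sqrt\eta$, we can solve this system to get
\[
K_\pm=m^2(I\mp m^2P)^{-1}\chi+O(\delta\eta^{-5}),
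\]
again in every coordinate.
Note that $\delta\eta^{-5}\le p^{-4}$.

Removing the superscripts $v$ in the same way gives
\[
d^2\tr\hM_+\hM_\pm=\tr(\Pi Q_+^v\Pi Q_\pm^v)=\tr(\Pi Q_+\Pi Q_\pm)+O(\eta^{-2}),
\]
and the last trace has expectation $\chi^TK_\pm$.
So the left side of the inequality in the lemma equals
\[
\frac{m^2}d\,\chi^T\left(k_+(I-m^2P)^{-1}+k_-(I+m^2P)^{-1}\right)\chi+O(p^{-3}).
\]
The matrix $m^2P$ is symmetric, and each of its eigenvalues $t$ lies in $(-1,1)$.
By Cauchy--Schwarz,
\[
\frac{k_+}{1-t}+\frac{k_-}{1+t}\ge\tfrac12\left(\sqrt{k_+}+\sqrt{k_-}\right)^2 .
\]
The lemma follows, because $|\chi|^2=d$ and $m^2=1-O(p^{-2})$.
\end{proof}

\section{Conclusion}

The usual way to use a barrier is to fix its height and prove that some object fits beneath it.
Here the heights were chosen by a maximization, which made the existence of a signing automatic and supplied the concentration estimates.
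The work lay in bounding the heights, and this could be done one vertex at a time, with no union bound over the graph.

Three questions remain open.
First, we have not determined the order of the error term in \eqref{eq:main}.
We made no attempt to optimize the exponent $1/200$, and there is a wide gap between our bound and the excess $cd^{-15/2}$ reported in~\cite{Bei1}.
Second, the degree from which Theorem~\ref{thm:main} improves on $\sqrt{5(d-1)}$ is very large, and we have not computed it.
For small $d$ we improve on earlier bounds only when the girth is large, and we do not know whether $2\sqrt d$ is attainable for every $d$.
Third, unlike the arguments of~\cite{JSS,Bei2}, ours does not provide an efficient algorithm.
It would be interesting to know whether one can sample from a calibrated measure in polynomial time.

\end{document}
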